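\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage{enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newcommand{\IA}{\mathbb{A}}
\newcommand{\IB}{\mathbb{B}}
\newcommand{\IG}{\mathbb{G}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Kb}{\overline{K}}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\def\Gal{\mathrm{Gal}}
\def\End{\mathrm{End}}
\def\Spec{\mathrm{Spec}}
\def\Gr{\mathrm{Gr}}
\def\per{\mathrm{per}}
\def\pr{\mathrm{pr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
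\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{An infinitesimal $p$-adic Andr\'e--Oort theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove theorems of Manin--Mumford and Andr\'e--Oort type for closed formal subschemes of the deformation space of an arbitrary $p$-divisible group. A component of the Zariski closure of any subset of a fibre of the period map is a component of the preimage of an orbit closure of its monodromy group. The CM points on a formal subscheme lie on weakly special subvarieties of finitely many types, each passing through a point of bounded degree. Both results come from a Schanuel-type inequality for the values of solutions of convergent differential equations at points of a $p$-adic Lie extension.
\end{abstract}

\maketitle

\section{Introduction}

A theorem of Y.~Andr\'e \cite{And} says that an irreducible plane curve through infinitely many pairs of singular moduli is a horizontal line, a vertical line or a modular curve. It is the first case of the Andr\'e--Oort conjecture, the modular counterpart of Manin--Mumford. For roots of unity, V.~Serban showed that the polynomials in such statements may be replaced by $p$-adic power series (see also P.~Monsky \cite{Mon}):

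\begin{proposition}[\cite{Ser1}]\label{prop:serban}
Let $F/\IQ_p$ be finite. The Zariski closure in $\Spec(\calO_F[[T_1,\ldots,T_n]])$ of a set of torsion points of $\widehat{\IG}_m^n$ is a finite union of torsion translates of formal subtori.
\end{proposition}

By Serre--Tate theory this is a statement about the CM lifts of an ordinary $p$-divisible group. Other deformation spaces have in general no group law. We show that they are nevertheless rigid in the same way.

Let $k$ be an algebraically closed field of characteristic $p$, let $K$ be a finite extension of $K_0=W(k)[1/p]$, and let $\IB^m\subset\Kb^m$ be the open unit polydisc. A subset of $\IB^m$ is \emph{Zariski closed} if it is defined by power series with coefficients in the ring of integers of a finite extension of $K$. The \emph{degree} of a point $x$ is $[K(x):K]$. The lifts $X_x$ of a $p$-divisible group $X_0/k$ of height $h$ are parametrized by the points $x$ of some $\IB^m$. We call $x$ a \emph{CM point} if $\End(X_x)\otimes\IQ_p$ contains a commutative semisimple algebra of dimension $h$, where endomorphisms are taken over $\calO_{\Kb}$. The simplest new case of our results is Andr\'e's theorem for two supersingular discs.

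\begin{proposition}\label{prop:twodiscs}
Let $X_0$ be the formal group of dimension one and height two, and let $f\in\calO_K[[T_1,T_2]]$ be irreducible. Suppose that
$$f(x_n,y_n)=0$$
for two sequences of CM points whose degrees both tend to infinity. Then there is an isogeny of $X_0$ which lifts to an isogeny $X_x\to X_y$ at every zero $(x,y)$ of $f$.
\end{proposition}

For general $X_0$, let $(D,\varphi)$ be its covariant isocrystal and let
$$\per:\IB^m\longrightarrow \Gr(D)$$
be the period map, which sends $x$ to the Hodge filtration of $X_x$. It is \'etale, and for $\widehat{\IG}_m^n$ it is the logarithm. Its fibres are therefore the analogues of the torsion subgroup. An algebraic subgroup $M\subset\GL(D)$ is \emph{of monodromy type} if it is connected, has no nontrivial characters over $\Kb$, is defined over $K_0$ and satisfies $\varphi M\varphi^{-1}=M$. A \emph{weakly special subvariety of type $M$} is a connected component of the preimage under $\per$ of an orbit of $M$.

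\begin{theorem}\label{thm:main}
Let $X_0$ be any $p$-divisible group over $k$.
\begin{enumerate}
\item Let $Z$ be an irreducible component of the Zariski closure of a subset of a fibre $\per^{-1}(y)$. Then $Z$ is an irreducible component of $\per^{-1}(\overline{M\cdot y})$ for a group $M$ of monodromy type, namely the monodromy group $M(Z)$ of Definition \ref{def:frame}.
\item Let $Z\subset\IB^m$ be Zariski closed. Let $\Sigma$ be the set of all CM points, or more generally a set of points $x$ for which the $X_x$ lie in finitely many isogeny classes. There are an integer $N$ and groups $M_1,\ldots,M_n$ of monodromy type with the following property. Every point of $\Sigma\cap Z$ lies on a weakly special subvariety $S\subset Z$, of one of the types $M_j$, which contains a point of degree at most $N$.
\end{enumerate}
\end{theorem}

In particular, the CM points of $Z$ have bounded degree outside the positive-dimensional weakly special subvarieties of $Z$. The conclusion is strongest when there are few groups of monodromy type:

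\begin{corollary}\label{cor:LT}
Let $X_0$ be the one-dimensional formal group of prime height $h$. A nonzero power series in $\calO_K[[T_1,\ldots,T_{h-1}]]$ has only finitely many zeros in each fibre of the period map, and the CM points at which it vanishes have bounded degree.
\end{corollary}

The proof makes little use of $p$-divisible groups. It applies to the fundamental solution $\Phi:\IB^m\to\GL_h$ of any convergent connection, and gives the following inequality.

\begin{theorem}\label{thm:schanuelintro}
Let $K_\infty/K$ be a Galois extension whose group is a $p$-adic Lie group. Let $V\subset\IB^m\times\GL_h$ be irreducible and Zariski closed, and let $Z$ be the Zariski closure of its projection to $\IB^m$. If $V$ contains a Zariski dense set of points $(x,\Phi(x))$ with $x\in K_\infty^m$, then
$$\dim V\geq\dim M(Z).$$
\end{theorem}

Theorems of Ax--Schanuel type \cite{Ax,BCFN} bound $\dim V$ when a single analytic component of the intersection of $V$ with the graph of $\Phi$ is dense in $V$. Here the intersection may be discrete.

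The idea of the proof, given in Section \ref{sec:frames}, is as follows. By a theorem of S.~Sen \cite{Sen}, a point of $K_\infty$ of large degree has many Galois conjugates within a fixed distance $r<1$. Parallel transport over that distance is given by bounded power series. So the transcendental relation between a point and a nearby conjugate becomes Zariski closed, and it forces $V$ to have continuous symmetries. Moving a special point by a bounded amount with the Galois group is an idea of J.~Boxall \cite{Box}, and our tubes around the diagonal replace the Hecke correspondences of B.~Edixhoven \cite{Edi}. We find the symmetries by \'E.~Cartan's method of differential invariants. The Maurer--Cartan argument in the proof of Theorem \ref{thm:schanuel} is adapted from \cite{BCFN}.

The earlier results for power series known to us need a group law. Serban \cite{Ser2,Ser3} treats torsion and division points of $p$-divisible formal groups by Boxall's method, and L.~Berger \cite{Ber} treats common torsion points of two formal groups. Formal linearity and $p$-adic approximation in the ordinary locus of Siegel space are studied by B.~Moonen \cite{Moo} and C.~Qiu \cite{Qiu}. For local Shimura varieties, S.~Howe and C.~Klevdal prove an Ax--Lindemann theorem \cite{HK2}, observe that the naive Andr\'e--Oort statement is false, and raise the question of a reasonable local version \cite{HK3}. Theorem \ref{thm:main} provides one for formal subschemes of deformation spaces.

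Their observation also shows that the degree bound in (2) cannot be replaced by finiteness. In a suitable coordinate on the supersingular disc every point of $p\IZ_p$ is CM, so the graph of any series in $T\IZ_p[[T]]$ contains infinitely many CM pairs. Finally, we point out two things that we do not prove. We give no analogue of the Tate--Voloch distance bound of \cite{Ser1}. Also, our weakly special subvarieties are defined by orbits of monodromy groups, and we do not show in general that they come from local Shimura subdata in the sense of \cite{HK2}.

\section{Schanuel for convergent connections}\label{sec:frames}

Let $\pi$ be a uniformizer of $K$ and put $\Lambda_m=\calO_K[[T_1,\ldots,T_m]]$. We replace $K$ by a finite extension whenever convenient. All points are $\Kb$-points, irreducible means geometrically irreducible, and $|x|$ is the maximum norm. Zariski closed subsets of $\IB^m\times\GL_h$ are defined by polynomials on $\GL_h$ with coefficients in $\Lambda_m\otimes\Kb$.

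\subsection{Formal schemes and finiteness results}
A \emph{formal variety} is an irreducible Zariski closed subset $Z\subset\IB^m$. We regard it also as a reduced rigid space. Let $I(Z)\subset\Lambda_m$ be its ideal and $R=\Lambda_m/I(Z)$. The \emph{special fibre} of $Z$ is $\Spec(R/\pi)$, and a \emph{rational function} on $Z$ is a quotient of elements of $R\otimes\Kb$. We use the following known facts.

\begin{enumerate}[(I)]
\item\label{F1} If $d=\dim Z$, there are $d$ linear forms over $W(k)$ which make $R$ a finite extension of $\Lambda_d$ (Noether normalization). The scheme $\Spec(R[1/p])$ and the rigid space have the same closed points and completed local rings \cite[7.1.9]{dJ}.
\item\label{F2} The rigid space $Z$ and its nonempty Zariski open subsets are irreducible \cite[\S2.2 and Theorem 2.3.1]{Con}. So an analytic function on such a subset which vanishes near one point is zero.
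\item\label{F3} A bounded analytic function on $Z$ is rational, by \cite[7.3.6, 7.4.1]{dJ} applied to the normalization. Hence a meromorphic function which is algebraic over the rational functions is rational: a multiple of it is integral over $R$, so is analytic and bounded on the normalization.
\item\label{F4} Given $f_1,\ldots,f_n\in\Lambda_m$, the number of isolated points of a subset of $\IB^m$ defined by $\Kb$-linear combinations of the $f_j$ is bounded. Indeed, expand the completion of $\Kb$, as a valued field, by the separated power series of \cite{Lip}, which include $\Lambda_m$. By \cite{Lip,LR}, the members of a definable family of subsets of the line all belong to one semialgebraic family, so the finite members have bounded size. Apply this to the coordinates of the isolated points.
\end{enumerate}

Families of points will be indexed by a set with an ultrafilter, and \emph{almost all} refers to that ultrafilter. The power series vanishing at almost all members of a family $(z_i)$ in $\IB^m$ form a prime ideal. After enlarging $K$ it defines a formal variety, the \emph{limit variety} of $(z_i)$. Each nonempty Zariski open subset of it contains almost all $z_i$. So a rational function vanishing at almost all $z_i$ is zero.

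Inequalities can be passed to the limit variety by adjoining coordinates. Suppose that $f\in\Lambda_m$ and $|f(z_i)|\leq r<1$ for all $i$. Choose $n$ with $r^n<|\pi|$ and adjoin the coordinate $f(z_i)^n/\pi$. Then $|f|\leq|\pi|^{1/n}$ on the whole new limit variety. We call this \emph{recording} the inequality.

We also need an inequality of \L ojasiewicz type.

\begin{lemma}\label{lem:near}
Let $Z_1,\ldots,Z_n\subset\IB^m$ be formal varieties and let $\varepsilon<1$. There is $r<1$ such that any $x\in\IB^m$ with $|f(x)|\leq\varepsilon$ for all $f\in\bigcap I(Z_j)$ lies within distance $r$ of $\bigcup Z_j$.
\end{lemma}

\begin{proof}
Taking products of elements of the $I(Z_j)$ and replacing $\varepsilon$ by $\varepsilon^{1/n}$, we reduce to a single variety $Z$. Let $u:Z\to\IB^d$ be as in (\ref{F1}), and let $R$ have $\nu$ generators as a $\Lambda_d$-module. The fibres of $u$ have at most $\nu$ points. A linear form $\lambda$ over $\calO_K$ has a monic minimal polynomial $P_\lambda$ over $\Lambda_d$, of degree at most $\nu$. Its roots at a point of $\IB^d$ are the values of $\lambda$ on the fibre. Since $|P_\lambda(u(x),\lambda(x))|\leq\varepsilon$, some $z\in Z$ above $u(x)$ has $|\lambda(x-z)|\leq\varepsilon^{1/\nu}$. Choose $\nu m$ linear forms, any $m$ of which are independent modulo $\pi$. Some $m$ of them share the same $z$, and then $|x-z|\leq\varepsilon^{1/\nu}$.
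\end{proof}

The lemma applies in particular to all points of a closed set whose special fibre lies, as a set, in the union of those of the $Z_j$.

\subsection{Monodromy formulation}
Fix a Galois extension $K_\infty/K$ whose group is a $p$-adic Lie group. When $K$ is enlarged we replace $K_\infty$ by the compositum.

\begin{definition}\label{def:frame}
\leavevmode
\begin{enumerate}
\item A \emph{convergent frame} is an analytic map $\Phi:\IB^m\to\GL_h$ over $K$ such that, for every $r<1$, the matrix $\Phi(x)^{-1}\Phi(x')$ is bounded on $\{|x-x'|\leq r\}$.
\item A vector $w$ in an algebraic representation of $\GL_h$ over $\Kb$ is \emph{bounded on} a subset $Z\subset\IB^m$ if the function $\Phi^{-1}w$ is bounded on $Z$. The \emph{monodromy group} $M(Z)$ is the subgroup of $\GL_h$ fixing all vectors bounded on $Z$.
\item A set or family of points $x$ is \emph{moderate} if the degrees $[K_\infty(x):K_\infty]$ are bounded.
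\end{enumerate}
\end{definition}

Fix a convergent frame $\Phi$. By Cauchy's estimates, $\Phi^{-1}d\Phi$ has coefficients in $\Lambda_m[1/p]$. A vector bounded on $Z$ is bounded on the set of points within any distance $r<1$ of $Z$. The pullback of $\Phi$ under a coordinate projection $\IB^{m'}\to\IB^m$ is a convergent frame, which we again call $\Phi$. The precise form of Theorem \ref{thm:schanuelintro} is:

\begin{theorem}\label{thm:schanuel}
Let $\Sigma\subset\IB^m$ be moderate, let $V$ be an irreducible component of the Zariski closure of $\{(x,\Phi(x)):x\in\Sigma\}$, and let $Z$ be the Zariski closure of the projection of $V$. Then
$$(x,\gamma)\longmapsto\Phi(x)\gamma^{-1}$$
is a submersion from a nonempty Zariski open subset of $V$ to $M(Z)$. Moreover $M(Z)$ is connected and has no nontrivial characters, and every vector it fixes is bounded on $Z$.
\end{theorem}

The next proposition connects $M(Z)$ with rational functions. It plays the role of the unipotence of the radical of monodromy groups (compare \cite{Cre}).

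\begin{proposition}\label{prop:line}
Let $Z$ be a formal variety and $w\neq0$ a vector. If the ratios of the coordinates of $F=\Phi^{-1}w$ are rational on $Z$, then $w$ is bounded on $Z$.
\end{proposition}

\begin{proof}
Choose a vector $v$ with entries in $\Lambda_m$ which is proportional to $F$ on $Z$ and not identically zero there. By an \emph{arc} we mean a tuple $\Delta\in(t\calO_K[[t]])^m$ whose reduction is nonzero and lies in the special fibre of $Z$.

We first show that $F\circ\Delta$ is bounded for each arc. Otherwise some coordinate $F_j\circ\Delta$ is unbounded, and its Newton polygon shows that it has infinitely many zeros $t_i$. By Lemma \ref{lem:near} there are $r<1$ and $z_i\in Z$ with $|z_i-\Delta(t_i)|\leq r$. Moving $z_i$ slightly, we may assume $v(z_i)\neq0$. Take a nonprincipal ultrafilter, record these inequalities, and form the limit variety of $(t_i,z_i)$. On it the vector
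$$\Phi(\Delta(t))^{-1}\Phi(z)v(z)$$
is bounded, hence rational. Where $v(z)\neq0$ it is a nonzero multiple of $F(\Delta(t))$. Its $j$-th coordinate vanishes on the family, hence identically. But $t$ is not constant on the limit variety, so its values fill a disc. Thus $F_j\circ\Delta=0$, a contradiction.

We may assume $d=\dim Z>0$. Let $u:Z\to\IB^d$ be as in (\ref{F1}), and consider a curve $\alpha=(t,\alpha_2(t),\ldots,\alpha_d(t))$ in $\IB^d$ with $\alpha_j\in t\calO_K[[t]]$. The special fibre of $u^{-1}(\alpha)$ has dimension one. Normalizing its components, we cover it by the reductions of finitely many arcs. An arc is a finite map, so its image is a formal variety. By Lemma \ref{lem:near} and the first step, $F$ is bounded on $u^{-1}(\alpha)$.

Each $F_j$ has a monic minimal polynomial over the analytic functions on $\IB^d$, whose roots at a point are the values of $F_j$ on the fibre of $u$. Any coefficient $a$ of this polynomial is therefore bounded on every $\alpha$, and it remains to see that $a$ is bounded. The condition $p^na\circ\alpha\in\calO_K[[t]]$ is closed for the $t$-adic topology on the space of curves $\alpha$. By Baire's theorem it holds on a ball for some $n$. After an automorphism of $\Lambda_d$, the centre of the ball is $(t,0,\ldots,0)$. Then for some $e\geq1$,
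$$p^na(t,t^es_2,\ldots,t^es_d)\in\calO_K[[t]]\qquad\text{for all }s_j\in\calO_K.$$
This substitution sends distinct monomials to distinct monomials in $t$ and the $s_j$. As $k$ is infinite, it follows that $p^na\in\Lambda_d$.
\end{proof}

We shall combine this with Chevalley's theorem that every closed subgroup of $\GL_h$ is the stabilizer of a line in some representation, and with the following remark.

\begin{lemma}\label{lem:groups}
Let $M\subset\GL_h$ be a connected algebraic group which acts trivially on every line it stabilizes in a representation of $\GL_h$. Then $M$ has no nontrivial characters, and every ideal of its Lie algebra $\fm$ is the Lie algebra of a connected normal subgroup.
\end{lemma}

\begin{proof}
A character of $M$ occurs as $U_2/U_1$ for $M$-stable subspaces $U_1\subset U_2$ of a representation of $\GL_h$. It is trivial because $\det U_1$ and $\det U_2$ are stable lines. So the radical of $M$ is unipotent. By Levi's theorem an ideal of $\fm$ is then the sum of a semisimple subalgebra and a subalgebra of nilpotent matrices. Both are algebraic, hence so is their sum.
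\end{proof}

\subsection{Nearby Galois conjugates}
Let $(x_i)$ be a moderate family in $\IB^m$, and let $(y_i)$ be a family in $\IA^l$ of bounded degree over $K$. We allow $l=0$. A \emph{model} is the limit variety $Z$ of a moderate family $z_i=(x_i,\ldots)\in\IB^{m'}$, together with rational maps $\gamma:Z\dashrightarrow\GL_h$ and $y:Z\dashrightarrow\IA^l$ such that
$$\gamma(z_i)=\Phi(x_i),\qquad y(z_i)=y_i$$
for almost all $i$. Models exist, since any $a\in\Kb$ is the quotient of $p^na$ by $p^n$, and both lie in $\IB^1$ for large $n$. On a model we put
$$c=\Phi\gamma^{-1}.$$
Then $c(z_i)=1$, and the form $c^{-1}dc=\gamma(\Phi^{-1}d\Phi)\gamma^{-1}-d\gamma\,\gamma^{-1}$ is rational. The main technical result is:

\begin{proposition}\label{prop:main}
There are a model $Z$, a nonempty Zariski open subset $Z^\circ$ and an integer $N$ with the following properties. The group $M=M(Z)$ is connected and has no nontrivial characters, and $c(Z^\circ)\subset M$. For almost all $i$, the point $z_i$ lies on a smooth irreducible Zariski closed subset $L_i\subset Z^\circ$ such that
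\begin{enumerate}
\item $y$ is constant on $L_i$;
\item $c:L_i\to M$ is a submersion;
\item $L_i$ contains a point of degree at most $N$.
\end{enumerate}
\end{proposition}

Let us first deduce the theorem.

\begin{proof}[Proof of Theorem \ref{thm:schanuel}]
On the set of $x\in\Sigma$ with $(x,\Phi(x))\in V$, choose an ultrafilter for which each nonempty Zariski open subset of $V$ contains almost all these points. Proposition \ref{prop:main}, with $l=0$, gives a model $Z_1$ with group $M_1\subset M(Z)$. Let $\widetilde V\subset V\times\GL_h$ be the Zariski closure of the image of
$$\iota=(x,\gamma,\Phi(x)):Z_1^\circ\longrightarrow V\times\GL_h,$$
and write its points as $(x,\gamma,\eta)$. By (\ref{F2}), $\widetilde V$ is irreducible and the image of any small open set of $Z_1^\circ$ is Zariski dense in it. It dominates $V$, and $\eta\gamma^{-1}\in M_1$ on it. Put
$$\psi=\eta\,\Phi(x)^{-1},\qquad \theta=d\psi\,\psi^{-1}=d\eta\,\eta^{-1}-\eta(\Phi^{-1}d\Phi)\eta^{-1}.$$
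The form $\theta$ is rational and $\psi\circ\iota=1$. Choose a smooth point $z\in Z_1^\circ$ at which $c:Z_1^\circ\to M_1$ is submersive, and general enough that at $v=\iota(z)$ the form $\theta$ has maximal rank and both $\widetilde V$ and the map $\widetilde V\to Z$ are smooth.

Near $v$, the map $\psi$ is a submersion onto a submanifold of $\GL_h$. At all points $\iota(z')$ with $z'$ near $z$, the image of $\theta$ is the tangent space $\fa$ of this submanifold at $1$. These points are Zariski dense, so $\theta$ takes values in $\fa$ everywhere. The Maurer--Cartan equation shows that $\fa$ is a Lie algebra. Let $A$ be the smallest algebraic group whose Lie algebra contains $\fa$. It is connected and normalizes $\fa$, and $\psi$ takes values in $A$ near $v$.

We claim that $A=M(Z)$. If $w$ is bounded on $Z$, then $\Phi^{-1}w$ is rational. The equalities $\gamma^{-1}w=\eta^{-1}w=\Phi^{-1}w$ hold on a Zariski dense subset of $\widetilde V$, hence identically. So $\psi$ and $\Phi\gamma^{-1}$ take values in $M(Z)$, and $A\subset M(Z)$. Conversely, let $\ell$ be an $A$-stable line. Then $\Phi(x)^{-1}\ell=\eta^{-1}\ell$ near $v$. Restrict this to a subvariety of $\widetilde V$ which is \'etale over $Z$ at $v$. We see that the ratios of the coordinates of $\Phi^{-1}\ell$ are algebraic over the rational functions on $Z$, hence rational by (\ref{F2}) and (\ref{F3}). By Proposition \ref{prop:line}, $\ell$ consists of vectors bounded on $Z$, so $M(Z)$ acts trivially on it. This proves the claim. With Lemma \ref{lem:groups} it also proves the last sentence of the theorem, and shows that the ideal $\fa$ is algebraic. Hence $\fa$ is the Lie algebra $\fm$ of $M(Z)$.

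Finally, $\Phi\gamma^{-1}=\psi^{-1}\cdot(\eta\gamma^{-1})$. Its differential at $v$, translated on the right to the identity, is $-\theta+\theta'$, where $\theta'$ takes values in the Lie algebra $\fm_1$ of $M_1$. On the image of $d\iota$ we have $\theta=0$ and $\theta'$ is onto $\fm_1$. Since $\theta$ is onto $\fm$, the differential is surjective. So $\Phi\gamma^{-1}:V\to M(Z)$ is submersive at the image of $v$, which we may take to be a smooth point. Its rank is that of a rational form, so it is submersive on a Zariski open set.
\end{proof}

Three lemmas are needed for Proposition \ref{prop:main}. The first is the only place where the nature of $K_\infty$ matters.

\begin{lemma}\label{lem:cluster}
Given integers $b$ and $n$, there is $r<1$ with the following property. If $[EK_\infty:K_\infty]\leq b$ and $[E:K]$ is finite and large enough, then there are $n$ distinct $K$-embeddings $\tau:E\to\Kb$ such that $|\tau a-a|\leq r$ for all $a\in\calO_E$.
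\end{lemma}

\begin{proof}
Every finite extension of $K$ is totally ramified. The field $E$ has degree at most $b$ over $E_0=E\cap K_\infty$. An embedding of $E_0$ within $r$ of the inclusion extends to an embedding of $E$ within $r^{1/b}$, as one sees by applying it to the Eisenstein polynomial of a uniformizer of $E$. So assume $E\subset K_\infty$.

Let $\Gamma=\Gal(K_\infty/K)$ and $\Gamma'=\Gal(K_\infty/E)$. Fix an open normal uniform subgroup of $\Gamma$, and let $\Gamma(s)$ be the group of its $p^s$-th powers. Let $e$ be the absolute ramification index of $K$. Sen's theorem \cite{Sen} gives a constant $c_0$ such that the upper ramification groups satisfy
$$\Gamma^{se+c_0}\subset\Gamma(s)\subset\Gamma^{se-c_0}$$
for all large $s$. Fix $j\geq1$ with $p^j\geq n$. Let $s$ be minimal with $\Gamma(s)\subset\Gamma'$; it is large when $[E:K]$ is. There is $g\in\Gamma(s-j)$ with $g^{p^{j-1}}\notin\Gamma'$, and the powers of $g$ give $p^j$ distinct embeddings of $E$.

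Put $G=\Gamma/\Gamma(s)$ and $u=(s-j)e-c_0$. By Sen's theorem, $g$ maps into $G^u$, and $G^{u-1}$ has order at most a constant $C$ independent of $s$. The lower index corresponding to $u$ is
$$\int_0^u[G:G^v]\,dv\geq |G|/C.$$
Hence $G^u$ moves the integers of $K_\infty^{\Gamma(s)}\supset E$ by at most $r=|\pi|^{1/C}$.
\end{proof}

\begin{lemma}\label{lem:point}
Let $Z^\circ$ be a smooth principal open subset of a formal variety and $\kappa:Z^\circ\to\IA^n$ a regular map of constant rank, all defined over $K$. There is $b$ such that every irreducible component $L$ of every fibre $\kappa^{-1}(a)$ contains a point $z'$ with $[K(z'):K(a)]\leq b$.
\end{lemma}

\begin{proof}
The fibre is smooth, so $L$ is open in it. By (\ref{F1}), linear forms over $W(k)$ give a finite surjection $u:\overline L\to\IB^{d}$ from the Zariski closure of $L$. The image of $\overline L\setminus L$ has smaller dimension, so it misses some $K$-point $a'$. Take $z'\in L$ above $a'$. Then $z'$ and its conjugates over $K(a)$ are isolated points of $Z^\circ\cap\{\kappa=a,\ u=a'\}$. After clearing denominators, the equations of this set are linear combinations of a fixed finite set of power series. Now apply (\ref{F4}).
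\end{proof}

If $P$ is an analytic map of constant rank on a smooth space $Z^\circ$, we write $P(Z^\circ,z)$ for the image of the germ of $Z^\circ$ at $z$. It is a smooth germ. The third lemma constructs the symmetry group of a model and its differential invariants.

\begin{lemma}\label{lem:cartan}
Let $Z$ be a model and $M=M(Z)$. Then $M$ is the smallest closed subgroup containing the values of $c$. It is connected and has no nontrivial characters. Moreover, there are a nonempty smooth principal open subset $Z^\circ$, a regular map $\kappa:Z^\circ\to\IA^n$ of constant rank whose coordinates include those of $y$, and a connected normal subgroup $H\subset M$, such that the map
$$P=(c\bmod H,\ y):Z^\circ\longrightarrow M/H\times\IA^l$$
has the following properties.
\begin{enumerate}[(a)]
\item We have $\ker dP=\ker d\kappa$, and at each $z$ the differential $dc$ maps this kernel onto the tangent space of $Hc(z)$.
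\item If $P(z)=P(z')$ and $P(Z^\circ,z)=P(Z^\circ,z')$, then $\kappa(z)=\kappa(z')$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $w$ is bounded on $Z$, the rational functions $\Phi^{-1}w$ and $\gamma^{-1}w$ agree at almost all $z_i$, so $cw=w$. Thus $c$ takes values in $M$, and in fact in its identity component, by (\ref{F2}) and because $c(z_i)=1$. If all values of $c$ stabilize a line $\ell$, then $\Phi^{-1}\ell=\gamma^{-1}\ell$ is rational, so $M$ acts trivially on $\ell$ by Proposition \ref{prop:line}. Chevalley's theorem and Lemma \ref{lem:groups} now give the assertions about $M$.

Regard $Q=(c,y)$ as a map to the group $\GL_h\times\IG_a^l$. Choose a smooth $Z^\circ$ with \'etale coordinates $t$, on which $\gamma$, $y$ and $Q^{-1}dQ$ are regular and $Q$ has constant rank $\rho$. Consider the germs at the identity
$$\calG_z=Q(z)^{-1}Q(Z^\circ,z).$$
Since $Q^{-1}dQ$ is regular, the Taylor coefficients of $t\mapsto Q(z)^{-1}Q(z+t)$ are regular functions of $z$. Shrink $Z^\circ$ so that a fixed $\rho\times\rho$ minor of its linear term is invertible. Then $\calG_z$ is a graph over a fixed set of $\rho$ affine coordinates, given by power series whose coefficients are regular functions of $z$. Let $\calJ$ consist of all these coefficients and the coordinates of $y$. Let $\kappa$ be a finite subset of $\calJ$, containing $y$, whose differentials span $d\calJ$ over the rational functions. Shrink $Z^\circ$ so that $\kappa$ has constant rank. Every member of $\calJ$ is then locally constant on the fibres of $\kappa$.

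Let $\fh$ be the space of $\xi\in\fm$ such that $(\xi,0)\cdot Q(z)$ lies in the image of $dQ$ for all $z\in Z^\circ$. By (\ref{F2}) it suffices to check this near one point. Therefore $c(z)^{-1}\fh c(z)$ is the space of elements of $\fm$ whose right-invariant vector field is tangent to $\calG_z$. This space is defined by linear equations whose coefficients are polynomials in the members of $\calJ$. So it depends rationally on $z$, and so does
$$\Phi^{-1}\fh\Phi=\gamma^{-1}(c^{-1}\fh c)\gamma.$$
Proposition \ref{prop:line}, applied to the line $\det\fh$, shows that $M$ normalizes $\fh$. By Lemma \ref{lem:groups}, $\fh$ is the Lie algebra of a connected normal subgroup $H$.

For (a) it suffices to show that $\ker d\kappa$ is the preimage under $dQ$ of $(\fh,0)\cdot Q(z)$. Near $z$, the map $Q$ is a submersion onto a manifold $S$, and the members of $\calJ$ come from functions on $S$. Left translation by elements of $H$ near $1$ preserves $S$ and these functions. This gives one inclusion. Conversely, let $z(t)$ be an analytic path in a fibre of $\kappa$ with $z(0)=z$. For small $t$ both $\calG_{z(t)}$ and $y(z(t))$ are constant. So
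$$\mu(t)=Q(z(t))Q(z)^{-1}\in M\times\{0\}$$
carries the germ of $S$ at $Q(z)$ into $S$. Differentiating at $t=0$ gives $\mu'(0)\in(\fh,0)$, and $dQ(z'(0))=\mu'(0)Q(z)$. This is the other inclusion.

For (b), note that $Q(Z^\circ,z)$ is stable under $H$ near $1$. Hence $\calG_z$ is the germ at the identity of the preimage of $P(z)^{-1}P(Z^\circ,z)$ in $M\times\IG_a^l$. The hypothesis thus gives $\calG_z=\calG_{z'}$ and $y(z)=y(z')$, so all members of $\calJ$ agree at $z$ and $z'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Choose a model $Z$ for which the generic rank of $Q=(c,y)$ is as small as possible. Take $Z^\circ$, $\kappa$, $H$ and $P$ from Lemma \ref{lem:cartan}, and enlarge $K$ so that everything is defined over it. Let $L_i$ be the component through $z_i$ of the fibre of $\kappa$. By (a) and (\ref{F2}), $P$ is constant on $L_i$. Lemma \ref{lem:point} gives points $z_i'\in L_i$ with
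$$[K(z_i'):K(\kappa(z_i))]\leq b,\qquad P(z_i')=(1,y_i).$$
The family $(z_i')$ is moderate, since $\kappa(z_i)$ is defined over $K(z_i)$.

We use minimality through the following claim. Let $Z^+$ be the limit variety of any moderate family $z_i^+=(z_i,z_i',\ldots)$, with projections $\pr$ and $\pr'$ to $Z$. Then for almost all $i$,
\begin{equation}\label{eq:onto}
P\circ\pr'\text{ maps the germ of $Z^+$ at $z_i^+$ submersively onto }P(Z^\circ,z_i').
\end{equation}
Indeed, $Z^+$ is a model by means of $\pr$. So $Q\circ\pr$ has the same generic rank as $Q$. This is the rank of a rational form, so it is attained at almost all $z_i^+$. There $\kappa\circ\pr$ has the same rank as $\kappa$, because $\ker dQ\subset\ker d\kappa$. Now $\kappa\circ\pr=\kappa\circ\pr'$, as these rational maps agree on the family. Thus $\kappa\circ\pr'$ has the rank of $\kappa$. By (a), $P\circ\pr'$ has the rank of $P$, which is \eqref{eq:onto}.

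Next we show that the degree of $z_i'$ is at most some $N$ for almost all $i$. Suppose not, and let $b'$ bound the degrees of the $y_i$. By Lemma \ref{lem:cluster} there is $r<1$ such that, for almost all $i$, more than $bb'$ embeddings of $K(z_i')$ are within $r$ of the inclusion. More than $b$ of them agree on $y_i$, and at most $b$ can agree on $\kappa(z_i')$. Taking the quotient of two of them, extended to $\Kb$, we find $\tau_i\in\Gal(\Kb/K)$ such that $z_i''=\tau_iz_i'$ satisfies
\begin{equation}\label{eq:conj}
|z_i''-z_i'|\leq r,\qquad P(z_i'')=P(z_i')=(1,y_i),\qquad\kappa(z_i'')\neq\kappa(z_i').
\end{equation}
Record the inequalities and form the limit variety $Z^+$ of $(z_i,z_i',z_i'')$. On it $\Phi(z')^{-1}\Phi(z'')$ is bounded. Hence
$$c(z')^{-1}c(z'')=\gamma(z')\,\Phi(z')^{-1}\Phi(z'')\,\gamma(z'')^{-1}$$
is rational by (\ref{F3}). It lies in $H$ on the family, hence identically. Likewise $y(z')=y(z'')$. So $P\circ\pr'=P\circ\pr''$, where $\pr''$ is the third projection. By \eqref{eq:onto} we get $P(Z^\circ,z_i')\subset P(Z^\circ,z_i'')$, and these smooth germs have the same dimension. Now (b) contradicts \eqref{eq:conj}. This proves (3).

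It remains to show that $H=M$, since (a) then gives (2), while (1) holds because $\kappa$ includes $y$. As $z_i'$ has degree at most $N$, we have $|z_i'|\leq|\pi|^{1/N}$. Record this and form the limit variety of $(z_i,z_i')$. On it $\Phi(z')$ is bounded, so $c(z')$ is rational. It lies in $H$ on the family, hence identically. By \eqref{eq:onto}, $c$ takes values in $H$ on a neighbourhood of $z_i'$ in $Z^\circ$, and therefore on all of $Z^\circ$. The first assertion of Lemma \ref{lem:cartan} gives $H=M$.
\end{proof}

\subsection{Statements for period maps}
Let $Y$ be a $K$-variety with an action of $\GL_h$, and let $s:\Spec(\Lambda_m[1/p])\to Y$ be a morphism. The associated \emph{period map} is $\per(x)=\Phi(x)s(x)$.

\begin{theorem}\label{thm:period}
\leavevmode
\begin{enumerate}
\item Let $Z$ be an irreducible component of the Zariski closure of a moderate subset of $\per^{-1}(y)$. Then $\per(Z)$ lies in the closure of $M(Z)\cdot y$ and contains a nonempty analytic open subset of this orbit.
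\item Let $Z$ be Zariski closed, and let $\Sigma\subset Z$ be a moderate set on which the degree of $\per(x)$ is bounded. There are an integer $N$ and monodromy groups $M_1,\ldots,M_n$ of formal varieties projecting into $Z$ with the following property. For each $x\in\Sigma$ there are a smooth connected rigid space $L$ and a map $f:L\to Z$, whose image contains $x$ and a point of degree at most $N$, such that $\per\circ f$ is a submersion to one of the orbits $M_j\cdot\per(x)$.
\end{enumerate}
The groups $M(Z)$ in \textup{(1)} and $M_j$ in \textup{(2)} are connected and have no nontrivial characters.
\end{theorem}

\begin{proof}
For (1), apply Theorem \ref{thm:schanuel} to the given points lying on $Z$, choosing a component $V$ which dominates $Z$. The closed condition $\gamma s(x)=y$ holds on $V$. So $\per(x)=\Phi(x)\gamma^{-1}\cdot y$ on $V$. The projection of $V$ contains a Zariski open subset of $Z$, and the claim follows using (\ref{F2}).

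For (2), take any ultrafilter on $\Sigma$. Almost all $\per(x)$ lie in one affine chart of $Y$. Apply Proposition \ref{prop:main}, taking their coordinates as the family $(y_i)$. The model projects into $Z$ and satisfies $\gamma s=y$, so that $\per=c\cdot y$ on it. The sets $L_i$ therefore give the conclusion for almost all $x$, with a single pair $(M,N)$. Let $\Sigma(M,N)$ be the set of $x$ for which the conclusion holds with this pair. We have shown that every ultrafilter on $\Sigma$ contains one of these sets. Hence finitely many of them cover $\Sigma$.
\end{proof}

\section{Andr\'e--Oort for deformation spaces}

\subsection{Arbitrary $p$-divisible groups}
Let $\sigma$ be the Frobenius of $K_0$. Choose a basis of $D$ and write $\varphi=\beta\sigma$. The crystal of the universal deformation of $X_0$ gives a free $W(k)[[T]]$-module with a connection, a Frobenius and a Hodge filtration $s$. By Dwork's trick \cite{Kat}, its horizontal trivialization $\Phi$ is analytic on $\IB^m$, is defined over $K_0$, and satisfies
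\begin{equation}\label{eq:frob}
\Phi(T)\Psi(T)=\beta\,\Phi^\sigma(T^p),\qquad\Psi\in\GL_h\bigl(W(k)[[T]][1/p]\bigr).
\end{equation}
The period map is $\per=\Phi s$. It is \'etale, and a quasi-isogeny $\delta$ of $X_0$ lifts to a quasi-isogeny $X_x\to X_{x'}$ if and only if $\per(x')=\delta\,\per(x)$; see \cite[5.15--5.17, 5.37]{RZ}.

\begin{lemma}\label{lem:frob}
The map $\Phi$ is a convergent frame. For any formal variety $Z$ in $\IB^m$, or in a larger polydisc projecting to it, $M(Z)$ is defined over $K_0$ and $\varphi M(Z)\varphi^{-1}=M(Z)$.
\end{lemma}

\begin{proof}
The connection is integral, so Taylor's formula bounds $\Phi(x)^{-1}\Phi(x')$ for $|x-x'|\leq|p|$. By \eqref{eq:frob},
$$\Phi(x)^{-1}\Phi(x')=\Psi(x)\,\Phi^\sigma(x^p)^{-1}\Phi^\sigma(x'^p)\,\Psi(x')^{-1}.$$
So boundedness for the radius $\max(|p|,r^p)$ implies boundedness for the radius $r$. Iterating, we reach every $r<1$.

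Let $U$ be a representation defined over $\IQ$, and $U^Z$ the space of its vectors bounded on $Z$. The conjugates of $Z$ over $K_0$ all have the same reduced special fibre. By Lemma \ref{lem:near} they have the same bounded vectors, so $U^Z$ is defined over $K_0$. Extend $\sigma$ to $\Kb$. For $f\in I(Z)$, the series $f^\sigma(T^p)-f(T)^p$ has coefficients in the maximal ideal of a fixed finite extension of $K$. By Lemma \ref{lem:near}, the points $x^p$ with $x\in Z$ lie within some distance $r<1$ of $\sigma Z$. If $w\in U^Z$ is $K_0$-rational, then $(\Phi^\sigma)^{-1}\sigma(w)$ is bounded on $\sigma Z$. Hence
$$\Phi(x)^{-1}\beta\sigma(w)=\Psi(x)\,\Phi^\sigma(x^p)^{-1}\sigma(w)$$
is bounded on $Z$. Thus $\varphi$ preserves every $U^Z$, and so normalizes $M(Z)$.
\end{proof}

\begin{lemma}\label{lem:isog}
Let $X$ be a $p$-divisible group over $\calO_K$. If $X_x$ is isogenous to $X$ over $\calO_{\Kb}$, then $x$ is defined over $K(X[p^\infty])$ and $\per(x)$ is defined over $K$.
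\end{lemma}

\begin{proof}
Let $\alpha:X\to X_x$ be an isogeny. Its kernel is the flat closure of its generic fibre, so it is defined over the integers of some $K(X[p^n])$. The same holds for $X_x$. The identification of the special fibre with $X_0$ descends too, since all residue fields equal $k$. This proves the first claim. For $\tau\in\Gal(\Kb/K)$, the isogenies $\alpha$ and $\tau(\alpha):X\to X_{\tau x}$ have the same reduction. So $\tau(\alpha)\alpha^{-1}$ lifts the identity of $X_0$, and $\tau\per(x)=\per(\tau x)=\per(x)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
A fibre of $\per$ lies in one isogeny class. A CM $p$-divisible group over $\calO_{\Kb}$ is determined up to isogeny by its CM algebra and $p$-adic CM type \cite[\S3.7]{CCO}, and there are finitely many of these in a given height. So in both parts we have finitely many isogeny classes. Enlarge $K$ so that they have representatives over $\calO_K$, and let $K_\infty$ be generated by the torsion points of the representatives. Its Galois group is a closed subgroup of a linear group over $\IZ_p$. By Lemma \ref{lem:isog}, Theorem \ref{thm:period} applies, and by Lemma \ref{lem:frob} the groups it gives are of monodromy type.

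In (1), since $\per$ is \'etale, $Z$ has the same dimension as $M(Z)\cdot y$ and as the preimage of its closure. So $Z$ is an irreducible component of that preimage. In (2), the space $\per^{-1}(M_j\cdot\per(x))$ is smooth, and $L$ maps submersively to its connected component $S$ through $x$. The equations of $Z$ vanish on an open subset of $S$, so $S\subset Z$.
\end{proof}

\subsection{Lubin--Tate spaces and formal tori}
Let $X_0$ be a one-dimensional formal group of height $h$. Then $\calD=\End(X_0)\otimes\IQ_p$ is a central division algebra of degree $h$, and $\End(D)=\calD\otimes K_0$. The Lie algebra of a group of monodromy type is $\varphi$-stable, so it comes from a $\IQ_p$-subalgebra of $\calD$, and the group descends to an algebraic subgroup of $\calD^\times$. Its unipotent radical is trivial, since $\calD$ has no nonzero nilpotent elements. Having no characters, it is semisimple. The same applies to such subgroups of $\GL(D)\times\GL(D)$.

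\begin{proof}[Proof of Corollary \ref{cor:LT}]
By Theorem \ref{thm:main} it suffices to show that a nontrivial group $M$ of monodromy type is $\SL(D)$, as this acts transitively on the Grassmannian. A maximal $\IQ_p$-torus of $M$ lies in the norm-one torus of a subfield $E\subset\calD$ of degree $h$. As $h$ is prime, some element of the Galois group acts on the embeddings of $E$ as an $h$-cycle, and so acts irreducibly on the rational characters of the norm-one torus. The two tori are therefore equal. The roots of $M$ now form a nonempty set of roots of $\SL_h$, closed under addition and stable under an $h$-cycle. Such a set contains all roots.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:twodiscs}]
Let $Z$ be a component of $\{f=0\}$ containing infinitely many of the pairs. Both coordinates are nonconstant on $Z$. Apply Theorem \ref{thm:period}(2) to the frame $\Phi\oplus\Phi$, with $Y=\IP^1\times\IP^1$, at a pair of degree greater than $N$. We obtain a group $M\subset\GL(D)\times\GL(D)$ of monodromy type and a one-dimensional orbit of $M$ whose closure contains $\per(Z)$.

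Let $\calD^0$ be the simple three-dimensional Lie algebra of elements of trace zero in $\calD$. The Lie algebra of $M$ comes from a semisimple subalgebra of $\calD^0\times\calD^0$. Neither projection of the orbit is a point, so this subalgebra maps onto both factors. It is not the whole product, because the orbit is a curve. It is therefore the graph of an automorphism of $\calD^0$, which is conjugation by some $\delta\in\calD^\times$. The only one-dimensional orbit of $M$ is then the graph of $\delta$.

So $\per(y)=\delta\,\per(x)$ on $Z$, and at each point of $Z$ some $p^a\delta$ lifts to an isogeny. For fixed $a$ this happens on a Zariski closed set defined over $W(k)$ \cite[Proposition 2.9]{RZ}. Since $Z$ is uncountable and its proper closed subsets are finite, one of these sets contains $Z$. It then contains the conjugates of $Z$, which cover $\{f=0\}$.
\end{proof}

We end by returning to $\widehat{\IG}_m^n$. Here
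$$\Phi(x)=\begin{pmatrix}1_n&\log(1+x)\\0&1\end{pmatrix}$$
satisfies \eqref{eq:frob} with $\beta=\mathrm{diag}(p^{-1},\ldots,p^{-1},1)$. By the proof of Lemma \ref{lem:frob}, each $M(Z)$ is a subspace of $\IG_a^n$ defined over $\IQ_p$, so it is the Lie algebra of a formal subtorus $\mathcal{T}$. The components of $\log^{-1}(M(Z))$ are the torsion translates of $\mathcal{T}$, and Theorem \ref{thm:period}(1) recovers Proposition \ref{prop:serban}. Theorem \ref{thm:schanuel} allows the equation $\log(1+x)=0$ to be replaced by arbitrary relations between $x$ and its logarithm:

\begin{corollary}
Let $V\subset\IB^n\times\IA^n$ be irreducible and Zariski closed. Suppose it contains a Zariski dense set of points $(x,\log(1+x))$ with $x$ in a moderate set. Then the projection of $V$ lies within some distance $r<1$ of a formal subtorus of dimension at most $\dim V$.
\end{corollary}

\begin{proof}
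Let $Z$ be the closure of the projection and $\mathcal{T}$ the subtorus attached to $M(Z)$. By Theorem \ref{thm:schanuel}, $\dim\mathcal{T}\leq\dim V$, and $\log\chi$ is bounded on $Z$ for each character $\chi$ of $\widehat{\IG}_m^n$ trivial on $\mathcal{T}$. By Lemma \ref{lem:near} it is bounded on every arc $\Delta$ whose reduction lies in the special fibre of $Z$. If $\chi\circ\Delta-1$ were nonzero modulo $\pi$, it would map $\IB^1$ onto $\IB^1$, and $\log\chi\circ\Delta$ would be unbounded. So $\chi=1$ on every curve in the special fibre of $Z$, hence on the whole reduced special fibre. Lemma \ref{lem:near} finishes the proof.
\end{proof}

\end{document}
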